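\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,stmaryrd}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\pb}{\overline{\mathfrak{p}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Ext}{\mathrm{Ext}}
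\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ver}{\mathrm{Ver}_{\varphi}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\newcommand{\iw}[1]{\llbracket #1\rrbracket}

\title[Tamagawa numbers and symmetric groups]{The equivariant Tamagawa number conjecture for symmetric groups over extensions of imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L/K$ be a Galois extension of number fields whose group has only virtual permutation characters, for instance a symmetric group. We prove the $p$-part of the equivariant Tamagawa number conjecture at $s=0$ for $L/K$ whenever $K$ contains an imaginary quadratic field in which $p$ splits and $L/K$ is unramified above one of the two primes over $p$. For multiquadratic extensions no condition on ramification is needed. The prime $2$ is allowed, and we assume neither Leopoldt's conjecture nor the vanishing of a $\mu$-invariant.
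\end{abstract}

\maketitle

\section{Introduction}

Let $L/K$ be a finite Galois extension of number fields with group $G$. Chinburg \cite{Ch} conjectured that both the additive and the multiplicative Galois structure of $L$ are governed by Artin root numbers. The refinement of the additive conjecture by Bley and Burns \cite{BB} decomposes into local problems. These were formulated by Breuning \cite{Br} and lifted to Iwasawa theory by Nickel \cite{Ni}. All these statements express that the equivariant Tamagawa number conjecture of Burns and Flach \cite{BF2} is compatible with the functional equation.

This article is about the global conjecture itself, for the pair $(h^0(\mathrm{Spec}\,L),\Z[G])$. We refer to it as the ETNC for $L/K$. It implies Chinburg's multiplicative $\Omega_3$-conjecture \cite{Bu} and, for abelian $G$, the conjectures of Rubin--Stark and of Mazur--Rubin--Sano \cite{BKS}.

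The ETNC is known for quadratic extensions, for fields abelian over $\Q$ \cite{BG,Fl}, and at most primes for abelian extensions of imaginary quadratic fields \cite{Bl,BH}. Its minus part is known for abelian CM extensions \cite{BBDS,DKS}. Further cases, some of them conditional, are in \cite{BF2,Buc,JN1,JN2}. We are not aware of an infinite family with non-solvable group for which the conjecture has been established.

Say that $G$ is \emph{of permutation type} if each of its characters is an integral linear combination of permutation characters. All products of symmetric groups are of this type. For such $G$ the class number formula determines every leading term, and the ETNC becomes a system of congruences between the class numbers of the intermediate fields. Our main result proves these congruences.

\begin{theorem}\label{thm:main}
Let $L/K$ be a Galois extension of number fields whose group $G$ is of permutation type, and let $p$ be a prime. Suppose that $K$ contains an imaginary quadratic field in which $p=\p\pb$ splits. Then the $p$-part of the ETNC holds for $L/K$ in each of the following cases.
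\begin{enumerate}
\item $L/K$ is unramified at the primes above $\p$.
\item $G$ is a product of symmetric groups and has abelian Sylow $p$-subgroups.
\end{enumerate}
\end{theorem}

In case (1) the ramification above $\pb$ and away from $p$ is arbitrary. Theorem \ref{thm:general} gives a version for all finite groups.

\begin{corollary}\label{cor:one}
Let $L/K$ be any Galois extension of number fields with group $G$ of permutation type, unramified at the primes dividing $|G|$. Let $k\not\subseteq L$ be an imaginary quadratic field in which these primes split. Then the full ETNC and the $\Omega_3$-conjecture hold for $Lk/Kk$.
\end{corollary}

An example is the $S_5$-extension of $\Q(\sqrt{-71})$ defined by $x^5-x-1$.

\begin{corollary}\label{cor:two}
Let $K$ contain an imaginary quadratic field in which $2$ splits. Then the ETNC and the conjectures of Rubin--Stark and Mazur--Rubin--Sano hold for every multiquadratic extension of $K$.
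\end{corollary}

The proof uses the $p$-adic $L$-functions of arbitrary finite extensions of an imaginary quadratic field. They are due to Colmez and Schneps \cite{CS}, and we construct them by a variant of the coherent Eisenstein class of Kings and Sprang \cite{KS}. Using the cocycles of Spie{\ss} and Dasgupta--Spie{\ss} \cite{Sp,DS}, we define derivatives at auxiliary primes and prove a class number formula for them. This is an analogue of Colmez's residue formula \cite{Co}.

For an abelian extension, the formula equates a product of derivatives with a product of regulators. Both are polynomials in the directions of differentiation, and for suitable auxiliary primes the regulators are irreducible. Unique factorization then separates the characters, and an argument in the style of Kolyvagin gives an abelian main conjecture (Theorem \ref{thm:mc}; compare \cite{Ru} for imaginary quadratic fields and \cite{Hs} for CM fields). We handle sequences of auxiliary primes with an ultrafilter, as Sweeting does in \cite{Sw}.

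The passage to non-abelian groups follows the strategy of Ritter and Weiss \cite{RW}. They obtain their congruences from Hilbert modular forms, which are not available here. We show by class field theory that congruences for cyclic layers suffice, and we prove those by localization in equivariant cohomology.

The method needs the imaginary quadratic subfield and does not reach arbitrary base fields. We also do not prove the local conjecture of \cite{Ni}.

In \S\ref{sec:alg} we give a criterion for a function on characters to come from a unit of the group ring. The analytic objects are studied in \S\ref{sec:L} and their cohomological counterparts in \S\ref{sec:coh}. We compare the two in \S\ref{sec:mc} and deduce the results above in \S\ref{sec:etnc}.

\subsection*{Notation and conventions}
We fix an imaginary quadratic field $k\subset\C$, a prime $p=\p\pb$ that splits in $k$, and an isomorphism $\C\simeq\C_p$ that induces $\p$. Let $W\subset\C_p$ be the ring of Witt vectors of $\overline{\mathbb F}_p$ and $\varphi$ its Frobenius.

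From now on all number fields contain $k$. For such a field $F$, let $\Sigma_F$ be the set of $k$-embeddings into $\C$. We put $d=d_F=[F:k]$, $N=N_{F/k}$ and $F_\p=F\otimes_kk_\p$. Absolute norms are written $\mathbf N$. Characters of the absolute Galois group $G_F$ are viewed as idele class characters, with uniformizers corresponding to arithmetic Frobenius elements $\Fr_v$. Sets of primes denoted $S$, $Q$ or $T$ are finite and contain no prime above $\p$.

Let $\Gamma=\Gal(k_\infty/k)\simeq\Z_p^2$. Let $\ell:\Gamma\to\Q_p$ be the homomorphism that is unramified outside $\p$ and equals $\log_p$ on the units at $\p$. Let $\Gamma'\simeq\Z_p$ be the quotient of $\Gamma$ that is unramified outside $\pb$. Neither $\ell$ nor $\Gamma\to\Gamma'$ vanishes on the decomposition group of any finite prime. The decomposition groups at $\p$ and $\pb$ are open in $\Gamma$.

\section{Algebraic preliminaries}\label{sec:alg}

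\subsection{Determinants and cyclic layers}
Let $\cG$ be a profinite group and $R(\cG)$ its group of virtual $\C_p$-valued characters with open kernel. For a square matrix $x$ over $W\iw{\cG}$ put $\Det(x)(\rho)=\det\rho(x)$. If $\cH$ is an open subgroup, restriction of scalars yields $x_\cH\in W\iw{\cH^\ab}$ with $\eta(x_\cH)=\Det(x)(\ind\eta)$ for all linear characters $\eta$ of $\cH$. We call a homomorphism $u:R(\cG)\to\C_p^\times$ \emph{integral} if for each open $\cH$ there is a unit $u_\cH\in W\iw{\cH^\ab}$ with $\eta(u_\cH)=u(\ind\eta)$ for all $\eta$.

A \emph{cyclic layer} is a pair of open subgroups $\cH\lhd\cH_0$ such that $C=\cH_0/\cH$ is cyclic of order $p^e>1$. Let $C_1=\cH'/\cH$ be its subgroup of order $p$. Let $\Ver:W\iw{\cH'^{\,\ab}}\to W\iw{\cH^\ab}$ be the $\varphi$-semilinear extension of the transfer. We consider the congruence
\begin{equation}\label{eq:T}
u_\cH\equiv\Ver(u_{\cH'})\pmod{\Tr_C\,W\iw{\cH^\ab}}
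\end{equation}
in the ring of $C$-invariants. The following is a form of Wall's congruence (compare \cite{RW}).

\begin{lemma}\label{lem:wall}
For every square matrix $x$, the elements $x_\cH$ satisfy \eqref{eq:T}.
\end{lemma}

\begin{proof}
We may assume that $\cG=\cH_0$ is finite and $\cH$ is abelian. Adjoin a variable $t$ with $\varphi(t)=t^p$. It suffices to treat the matrix $1+t(x-1)$, since both sides are then polynomials and we may put $t=1$. Both sides are multiplicative. Over $W[\cG]\iw t$ the matrix can be diagonalized by elementary operations, and every element of $1+tW[\cG]\iw t$ is a limit of products of elements $1-cg$. Here $g\in\cG$, and $c$ is a Teichm\"uller representative times a power of $t$. So let $x=1-cg$, and let $f$ be the order of $g$ in $C$.

If $f>1$, both sides equal $\prod_{\tau\in C/\langle g\rangle}(1-c^f(g^f)^\tau)$. If $f=1$, we must compare
\[
\prod_{\tau\in C}(1-cg^\tau)\quad\text{and}\quad\prod_{\tau\in C/C_1}(1-c^py^\tau),\qquad y=\prod_{\tau\in C_1}g^\tau .
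\]
Expand the first product as a sum over subsets of $C$. The subsets that are not $C_1$-stable form free orbits and contribute a trace. The others give the second product if $p$ is odd. If $p=2$, there is an additional term, namely twice a sum over the subsets of $C/C_1$ of odd cardinality. These form free $C/C_1$-orbits, so this term is also a trace.
\end{proof}

\subsection{A criterion for $p$-extensions}

\begin{prop}\label{prop:pgroup}
Let $\cP$ be the Galois group of the maximal pro-$p$ extension of a number field that is unramified above $\p$. Let $u:R(\cP)\to\C_p^\times$ be integral and satisfy \eqref{eq:T} for every cyclic layer. Then for each finite quotient $P$ of $\cP$, the restriction of $u$ to $R(P)$ lies in $\Det(W[P]^\times)$.
\end{prop}

\begin{proof}
Let $\cH\lhd\cH_0$ be open in $\cP$. Then every $\cH_0$-invariant element of $\cH^\ab$ is a transfer from $\cH_0$. Indeed, let $E$ be the fixed field of $\cH$. The corresponding statement holds for $G_E^\ab(p)$, because totally imaginary number fields have strict cohomological dimension $2$ (see \cite[(3.6.4), \S10.2]{NSW}). The group $\cH^\ab$ is the quotient of $G_E^\ab(p)$ by the principal units of $E_\p$. These inject by the Grunwald--Wang theorem, and they are cohomologically trivial.

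We argue by induction on $|P|$. Let $z\in P$ be central of order $p$. Units lift to $W\iw\cP$, so by Lemma \ref{lem:wall} we may assume that $u$ is trivial on $R(P/\langle z\rangle)$. For a subgroup $H$ of $P$ with preimage $\cH$, write $u_H$ for the image of $u_\cH$ in $W[H^\ab]$. If $z\in H$, then $u_H\equiv1$ modulo $1-z$. Define numbers $\nu_g$, indexed by the conjugacy classes of $P$, by
\[
\log_pu(\rho)=\sum_g\nu_g\,\rho(g).
\]

We claim that $\nu_g\in W$ for $g\ne1$. Put $H=\langle g,z\rangle$ and $C=Z_P(g)/H$. Let $h\in H\setminus H^p$, and let $X$ be the fibre of $\cH^\ab\to H$ over $h$. If a subgroup $H_0/H$ of $C$ fixes a point of $X$, then $h$ is a transfer from $H_0$. As $H$ is central in $H_0$, this means that $h=y^{[H_0:H]}$ with $y\in H_0$. Since $h\notin H^p$, the group $H_0/H$ is cyclic. By compactness we may replace $\cH^\ab$ by a finite quotient in which all stabilizers on $X$ are still cyclic.

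Consider the $C$-invariant element $u_\cH-\sum\Ver(u_{\cH'})$, where $\cH'/\cH$ runs over the subgroups of $C$ of order $p$. The term $\Ver(u_{\cH'})$ is supported on the fixed points of $\cH'$. So by \eqref{eq:T} the coefficient at a point of $X$ is divisible by the order of its stabilizer. The sum of these coefficients is therefore divisible by $|C|$. Each $\Ver(u_{\cH'})$ maps to $1$ in $W[H]$, because the transfer kills $z$. Hence the coefficient of $h$ in $u_H$ is divisible by $|C|$.

If $C\neq1$, it follows that $u_H$ is the product of a unit of $W[H^p]$ and an element of $1+|C|W[H]$. As $g\notin H^p$, the coefficient of $g$ in $\log u_H$ lies in $|C|W$. This also holds if $C=1$, since $\log$ maps $1+(1-z)W[H]$ into $(1-z)W[H]$. That coefficient is $|C|\nu_g$, and the claim follows.

The element $\sum\nu_gg$ vanishes on $P/\langle z\rangle$. So $\nu_1\in W$ as well, and the element is a sum of terms $(1-z)cg$ with $c\in W$. For an abelian group $H\ni z$ the map
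\[
\log:1+(1-z)W[H]\longrightarrow(1-z)W[H]
\]
is onto. Indeed, it is bijective on the level of $(1-z)^2$, and it induces $y\mapsto y-y^p$ on the quotient $\overline{\mathbb F}_p[H/\langle z\rangle]$. After dividing by a further determinant we may therefore assume that the values of $u$ are roots of unity.

By \cite[Theorem 7.3]{Ol}, the unit $u_H$ is now a power of $z$ whenever $z\in H$. If $H\ne P$, then \eqref{eq:T} for a layer of order $p$ shows that $u_H=1$. Thus $u$ is trivial on the non-linear irreducible characters. So is $\Det(z)$, and hence $u$ is a power of $\Det(z)$.
\end{proof}

\subsection{Arbitrary finite groups}

\begin{prop}\label{prop:reduction}
Let $G$ be finite and let $u:R(G)\to\C_p^\times$ be integral. Suppose that $\rho\mapsto u(\ind(\chi\otimes\rho))$ lies in $\Det(W[P]^\times)$ whenever $B\times P\le G$, where $P$ is a $p$-group, $B$ is cyclic of order prime to $p$ and $\chi$ is a linear character of $B$. Then $u\in\Det(W[G]^\times)$.
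\end{prop}

The hypothesis is automatic if $G$ has abelian Sylow $p$-subgroups.

\begin{proof}
The kernel of the decomposition map is generated by characters $\ind(\eta-\eta')$ with $\eta$ and $\eta'$ linear and congruent modulo the maximal ideal \cite[Proposition 1.8]{De}. So the reduction of $u$ factors through the Grothendieck group of $\overline{\mathbb F}_p[G]$. After dividing by a determinant, we may assume that this reduction is trivial.

By Brauer induction, $u$ corresponds to a central element of $W[\frac1p][G]$. Its $p^n$-th powers tend to $1$, so one of them lies in $\Det(W[G]^\times)$. By \cite[\S10.3]{Se} there is an integer $m$ prime to $p$ such that $m\cdot1_G=\sum\ind_{B\times P}^G\theta_B$, with virtual characters $\theta_B$ of the groups $B$. Hence $u(\rho)^m=\prod u(\ind(\theta_B\otimes\rho|_{B\times P}))$, and $u^m$ also lies in $\Det(W[G]^\times)$.
\end{proof}

We will use that a $G_{\Q_p}$-equivariant element of $\Det(W[G]^\times)$ with algebraic values lies in $\Det(\Z_p[G]^\times)$. To see this, approximate the unit by one that is defined over a finite unramified extension. The error is close to $1$, hence a determinant over that extension. Now apply Taylor's fixed point theorem \cite[Theorem 10A]{Fr}.

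\section{$p$-adic $L$-functions}\label{sec:L}

In this section a sign $\pm$ depends only on $d$ and on the number of primes involved. It does not depend on the fields or on $p$.

\subsection{The Eisenstein class}\label{subsec:eis}
Let $\mathcal E$ be an elliptic curve over $W$ with complex multiplication by $\mathcal O_k$ and $\mathcal E(\C)=\C/\mathcal O_k$. It is the canonical lift of its reduction. Fix an isomorphism of its formal group with $\widehat{\mathbb G}_m$. On torsion points this gives a character $\psi$ of $\Q_p/\Z_p$.

Let $F$ be a number field. Let $\mathbb A$ be its ring of finite adeles away from $\p$, and let $\Delta\subset F^\times$ be the group of elements that are units above $\p$. Let $\cS$ be the module of $\Z$-valued Schwartz functions on $\mathbb A$, and let $\cS^0$ be the kernel of evaluation at $0$.

For each $\mathcal O_k$-lattice $\mathfrak a\subset F$ with $\mathfrak a_\p=\mathcal O_{F_\p}$, put $\cA_{\mathfrak a}=\mathfrak a\otimes_{\mathcal O_k}\mathcal E$. These abelian schemes form a tower of \'etale isogenies on which $\Delta$ acts. The module $\cS$ is the direct limit of the groups of cycles supported on their torsion sections of order prime to $\p$.

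Let $\widehat\cA$ be the spectrum of their common completed local ring at the origin. Let $\fX$ be the inverse different of $F_\p$. A function on $\widehat\cA$ has the form
\[
f=\int_{\fX}\exp\Big(\sum_{\sigma\in\Sigma_F}\sigma(x)z_\sigma\Big)\,d\mu_f(x)
\]
with a $W$-valued measure $\mu_f$. Let $\fU$ be the set of generators of $\fX$ over $\mathcal O_{F_\p}$, and fix $x_0\in\fU$. Put $\delta_F=\det(\sigma(x_i))$ for a $\Z_p$-basis $(x_i)$ of $\fX$. Then $\omega=\delta_F\,dz$ generates $\Omega^d$, where $dz=\bigwedge dz_\sigma$. The operator
\[
\partial=N(x_0)^{-1}\prod_\sigma\partial/\partial z_\sigma
\]
is a polynomial over $W$ in the invariant vector fields. So it acts on $\Omega^d$ and annihilates $H^*(\cA_{\mathfrak a},\Omega^d)$. On measures it is multiplication by $N(x/x_0)$. Let $\mathcal M$ be the module of $W$-valued measures on $\fU$. We obtain a $\Delta$-equivariant map
\begin{equation}\label{eq:meas}
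\Omega^d(\widehat\cA)[\partial^{-1}]\longrightarrow\mathcal M,\qquad f\omega\longmapsto N(x_0/x)\,\mu_f|_{\fU}.
\end{equation}

For a finite set $Z\ni0$ of torsion sections of order prime to $\p$, consider the square
\[
\begin{array}{ccc}
R\Gamma_Z(\cA_{\mathfrak a},\Omega^d)&\longrightarrow&R\Gamma(\cA_{\mathfrak a},\Omega^d)\\
\downarrow&&\downarrow\\
R\Gamma_{0}(\widehat\cA,\Omega^d)&\longrightarrow&R\Gamma(\widehat\cA,\Omega^d),
\end{array}
\]
computed with functorial flasque resolutions. Pass to the limit over $\mathfrak a$ and $Z$. The left column has cohomology only in degree $d$, and the cycle class maps $\cS\to\Z$ into it. Inverting $\partial$ makes the upper right corner acyclic. Taking the fibres of the vertical maps and applying \eqref{eq:meas}, we obtain
\[
\Eis\in\Ext^{d-1}_{\Delta}(\cS^0,\mathcal M).
\]
It has the following two properties by construction.
\begin{enumerate}
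\item[(E1)] Its image under the connecting map of $0\to\cS^0\to\cS\to\Z\to0$ is $\pm\mathbf e$. Here $\mathbf e\in H^d(\Delta,\mathcal M)$ comes from the equivariant cycle class of the origin of $\widehat\cA$.
\item[(E2)] Let a group $\Pi$ fix a cycle $\phi$ on $\cA_{\mathfrak a}$ whose support $|\phi|$ avoids $0$. Then $\Eis(\phi)\in H^{d-1}(\Pi,\mathcal M)$ is the restriction of the unique equivariant class in $R\Gamma(\cA_{\mathfrak a}\setminus|\phi|,\Omega^d)[\partial^{-1}]$ with residue $\phi$.
\end{enumerate}

\subsection{The measure and its derivatives}
Let $S\ne\emptyset$ and $Q$ be disjoint sets of primes of $F$. Write $\mathbb A^Q$ for $\mathbb A$ with the factors in $Q$ removed. Let $\mathcal F_S^Q$ be the module of compactly supported, locally constant, $\Z$-valued functions on $(\mathbb A^Q)^\times/\prod_{v\notin S}\mathcal O_v^\times$. We view its elements as Schwartz functions on $\mathbb A^Q$. At $v\in S$ we extend by zero. At $v\notin S$ we replace the indicator function of $y\mathcal O_v^\times$ by that of $y\mathcal O_v$.

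Put $\mathfrak H=\R_{>0}^{\Sigma_F}/\R_{>0}$. Let $\mathcal V\subset(\mathbb A^Q)^\times$ be a compact open subgroup that is maximal outside $S$ and contains no global root of unity other than $1$. Then
\[
\cT=\Delta\backslash\big(\mathfrak H\times\R^Q\times(\mathbb A^Q)^\times/\mathcal V\big)
\]
is a finite union of tori, where $\Delta$ acts on $\mathfrak H$ through absolute values and on $\R^Q$ through valuations. Its fundamental class gives an element $\vartheta^Q\in H_{d-1+|Q|}(\Delta,\mathcal F_S^Q)$ that is independent of $\mathcal V$.

Let $\cS_q$ be the Schwartz space of $F_q$. Let $\widetilde\cS_q$ be the space of locally constant functions on $F_q^\times$ with bounded support. Let $R$ be a $W$-algebra of finite length. A continuous homomorphism $\lambda_q:F_q^\times\to R$ has a germ at $0$, which is an invariant element of $(\widetilde\cS_q/\cS_q)\otimes R$. Following \cite{Sp,DS}, we denote its coboundary by $c(\lambda_q)\in H^1(F_q^\times,\cS_q\otimes R)$. Evaluation at $0$ maps $c(\lambda_q)$ to $\lambda_q$.

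Let $\chi:G_F\to R^\times$ be a character of finite order that is unramified outside $S$ and $\p$ and trivial at each $q\in Q$. The function $\chi(y,x^{-1})^{-1}$ on $(\mathbb A^Q)^\times\times\fU$ is $\Delta$-invariant, and we denote it by $\chi^{-1}$. We define
\[
\cL_S^Q(\chi;\lambda)=c_F^{-1}\Big\langle\Eis,\ \bigcup_{q\in Q}c(\lambda_q)\cap\chi^{-1}\vartheta^Q\Big\rangle\in R,
\qquad c_F=\pm\frac{N(x_0)\,\mathfrak f_F}{\delta_F\,\tau_F}.
\]
Here $\mathfrak f_F=[\fX:\mathcal O_{F_\p}]$, and $\tau_F$ is Deligne's local constant of the permutation representation of $G_{\Q_p}$ on $\Sigma_F$. It is formed with $\psi$ and with $\Z_p$ of volume $1$. The sign will be fixed in Proposition \ref{prop:interp}. We have $\tau_F^2=\pm\mathfrak f_F$, and inertia acts on both $\tau_F$ and $\delta_F$ through the sign of its action on $\Sigma_F$. Hence $c_F\in W^\times$.

The element $\cL_S^Q$ is linear in each $\lambda_q$. For $Q=\emptyset$ the definition makes sense for every locally constant function in place of $\chi$. It thus gives a $W$-valued measure $\cL_S=\cL_{F,S}$ on the Galois group of the maximal abelian extension of $F$ unramified outside $S$ and $\p$.

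\begin{lemma}\label{lem:formal}
With suitable orientations the following hold.
\begin{enumerate}
\item If $v\notin S\cup Q$, then $\cL^Q_{S\cup\{v\}}(\chi;\lambda)=(1-\chi(\Fr_v))\,\cL_S^Q(\chi;\lambda)$.
\item If $\lambda_q=\ord_q$, then $\cL_S^Q=\cL_S^{Q\setminus\{q\}}$.
\item Let $I$ be an ideal of $R$ and let $b\in I$. Let $\chi'$ be unramified outside $S\cup Q$ and $\p$. Suppose that $\chi'|_{F_q^\times}\equiv1+b\lambda_q\bmod bI$ for $q\in Q$, with homomorphisms $\lambda_q:F_q^\times\to R/I$. Then
\[
\cL_{S\cup Q}(\chi')\equiv(-b)^{|Q|}\,\cL_S^Q(\chi'\bmod I;\lambda)\pmod{b^{|Q|}I}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $1_{y\mathcal O_v^\times}=1_{y\mathcal O_v}-1_{y\pi\mathcal O_v}$ for a uniformizer $\pi$, and translation by $\pi$ preserves $\vartheta^Q$.

The $\mathcal O_q^\times$-invariant part of the sequence
\begin{equation}\label{eq:ses}
0\longrightarrow C_c(F_q^\times,\Z)\longrightarrow\cS_q\longrightarrow\Z\longrightarrow0
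\end{equation}
is the augmented cellular chain complex of $\R$. So its connecting map takes $\vartheta^Q$ to $\pm\vartheta^{Q\setminus\{q\}}$. Its class is represented by the cocycle $\pi\mapsto\pm1_{\mathcal O_q^\times}$, while $c(\ord_q)$ is represented by $\pi\mapsto\pm1_{\mathcal O_q}$. This gives (2).

For (3), multiplication by $\chi'^{-1}$ maps the resolution $\bigotimes_q[\cS_q\to\Z]$ of $\bigotimes_qC_c(F_q^\times,\Z)$ to the resolution $\bigotimes_q[\widetilde\cS_q\to\widetilde\cS_q/\cS_q]\otimes R$ of $\bigotimes_q\cS_q\otimes R$. The class $\vartheta^\emptyset$ comes from $\vartheta^Q$ in the top term. On the top term the map sends $1$ to the tensor product of the germs of $\chi'^{-1}$. This is $(-b)^{|Q|}\bigotimes\lambda_q$ modulo $b^{|Q|}I$. The sign is determined by (1) and (2).
\end{proof}

\subsection{Artin formalism}

\begin{prop}\label{prop:interp}
Let $\eta_i$ be characters of finite order of finite extensions $F_i$ of $F$, unramified outside $S$ and $\p$. Suppose that $\sum_{i\in I}\ind\eta_i=\sum_{i\in J}\ind\eta_i$ in $R(G_F)$. Then for every continuous character $\chi$ of $G_F$ unramified outside $S$ and $\p$,
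\[
\prod_{i\in I}\cL_{F_i,S}(\eta_i\chi)=\prod_{i\in J}\cL_{F_i,S}(\eta_i\chi).
\]
Moreover, no factor vanishes identically on the characters $\chi$ of $\Gamma$.
\end{prop}

\begin{proof}
Let $n$ be large in terms of $d$. Let $\chi$ be locally constant away from $\p$ and equal to $\chi_0N^n$ on $F_\p^\times$, with $\chi_0$ smooth. We compute $\cL_S(\chi)$.

Let $\phi$ be as in (E2), and let $\xi$ be a torsion point of $\p$-power order. Let $\Pi\subset\mathcal O_F^\times$ be a torsion-free subgroup of finite index and of norm one that fixes both. On $(\C^{\Sigma_F}\setminus0)\times\mathfrak H$ consider the Cauchy--Fantappi\`e form
\[
\beta=(d-1)!\,\frac{dz}{z_1\cdots z_d}\wedge dt_2\wedge\dots\wedge dt_d,\qquad t_i=\frac{h_i|z_i|^2}{\sum_jh_j|z_j|^2}.
\]
It is smooth, closed and $\Pi$-invariant, and its residue is $\pm$ the class of the origin. The series $\sum_{y\in F}\phi(y)\,\partial^{m}\beta(z-y)$, taken over the $y$ that are integral above $\p$, converges absolutely for $m\ge2$. Two equivariant classes with the same residue agree after applying $\partial^{d+1}$. So the series with $m=n-1$ computes $\partial^{n-1}\Eis(\phi)$.

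Restrict it to $\{\xi\}\times\Pi\backslash\mathfrak H$, integrate and unfold. For $z\in F^\times$ the functions $t_i$ map $\mathfrak H$ onto the open simplex, so that $\int_{\mathfrak H}\beta=\pm dz/z_1\cdots z_d$. One may differentiate under this integral. Therefore applying $(\prod\partial/\partial z_\sigma)^{n-1}$ and taking the coefficient of $dz$ at $\xi$ gives
\[
\pm\big((n-1)!\,\Omega^n\big)^d\sum_{y\bmod\Pi}\phi(y)\,N(y-\xi)^{-n}.
\]
Here $\Omega$ compares the complex and the $p$-adic coordinate on $\mathcal E$.

Write $g=\chi_0\cdot1_{\fU}$ as a linear combination of the characters $\xi$ of $\fX$, and sum over ideal classes. By \eqref{eq:meas} we get
\[
c_F\,\cL_S(\chi)=\pm\frac{N(x_0)}{\delta_F}\big((n-1)!\,\Omega^n\big)^d\,L_{S\cup\p}(\chi,0)\int_{F_\p^\times}\widehat g\,\chi_0\,d^\times y .
\]
The Fourier transform is formed with $\psi\circ\Tr$ and with $\fX$ of volume $1$, and the units have volume $1$ for $d^\times y$. By Tate's local functional equation, the integral is $\mathfrak f_F$ times the $\gamma$-factor of $\chi_0^{-1}|\cdot|$. Local constants are inductive in degree zero \cite{De}, and that of the trivial character is $1$ in this normalization. For the appropriate sign in $c_F$ we thus have
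\[
\cL_S(\chi)=\big((n-1)!\,\Omega^n\big)^d\,\gamma\big(\ind_{F_\p}^{\Q_p}\chi_0^{-1}|\cdot|\big)\,L_{S\cup\p}(\chi,0).
\]
The right-hand side is non-zero, additive and inductive. For fixed $n$ these characters determine a measure, and the proposition follows.
\end{proof}

\subsection{A class number formula}
Put
\[
\varrho_F=\frac{\tau_F}{\mathfrak f_F}\prod_{v\mid\p}(1-\mathbf Nv^{-1}).
\]
Let $w_F$ be the number of roots of unity in $F$, and let $h_T$ be its $T$-class number.

\begin{prop}\label{prop:cnf}
Let $v\notin Q$ be a prime not above $\p$. Let $(u_i)$ be a basis of the $(Q\cup\{v\})$-units modulo torsion, oriented by the real regulator. After multiplication by an integer that depends only on $F$, we have
\[
\cL_{\{v\}}^Q(1;\lambda)=\pm\varrho_F\,\frac{h_{Q\cup\{v\}}}{w_F}\,\det\big(\log_p\sigma(u_i),\,\lambda_q(u_i)\big)_{\sigma\in\Sigma_F,\,q\in Q}.
\]
\end{prop}

\begin{proof}
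Let $\Pi$ be the group generated by the $u_i$. The class $w_F\vartheta^Q$ is the boundary, under \eqref{eq:ses} at $v$, of a sum of copies of the fundamental class $[\Pi]$, one for each $(Q\cup\{v\})$-ideal class. Evaluation at $0$ and (E1) therefore give
\[
w_Fc_F\,\cL^Q_{\{v\}}(1;\lambda)=\pm h_{Q\cup\{v\}}\Big\langle\mathbf e_1\cup\bigcup_q\lambda_q,[\Pi]\Big\rangle,
\]
where $\mathbf e_1$ is the total mass of $\mathbf e$. As $H^d(\Pi,W)$ is torsion-free, it remains to show that
\[
\mathbf e_1=\pm\frac{N(x_0)}{\delta_F}\,\mathrm{vol}(\fU)\bigcup_\sigma\log_p\sigma\quad\text{in }H^d(\Delta,\C_p),
\]
where $\fX$ has volume $1$.

Let $B$ be the ring of functions on a closed polydisc in the generic fibre of the formal group, of radius close to $1$. The functions $z_\sigma$ cut out a finite reduced set of torsion points. So the equivariant Koszul complex $\bigotimes_\sigma[B\to z_\sigma^{-1}B]\,dz$ has cohomology only in degree $d$. The class of the origin is $\pm f\,dz/z_1\cdots z_d$, where $f$ is $1$ at the origin and $0$ at the other torsion points. Its image in $H^d(\Delta,B\,dz)$ is induced by the projection of the complex onto degree $0$.

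Let $E_\sigma$ be the dual of the map
\[
\partial/\partial x_\sigma:\langle1,\log_px_\sigma\rangle\longrightarrow\langle x_\sigma^{-1}\rangle,
\]
placed in degrees $0$ and $1$, where $x_\sigma=\sigma(x)$. Multiplication by $z_\sigma$ is dual to $\partial/\partial x_\sigma$. If the radius is close enough to $1$, integration over $\fU$ therefore defines an equivariant map from the Koszul complex to $\bigotimes E_\sigma$. In degree $0$ it is $\delta_F/N(x_0)$ times the total mass of \eqref{eq:meas}.

The complex $E_\sigma$ is quasi-isomorphic to $\C_p[-1]$, and its projection onto degree $0$ is the class $\pm\log_p\sigma$. The origin is mapped to $\pm\int_{\fU}d\mu_f$, and this equals $\pm\mathrm{vol}(\fU)$ by Fourier inversion.
\end{proof}

\subsection{Congruences in cyclic layers}

\begin{prop}\label{prop:smith}
Let $E/F$ be cyclic with group $C$ of order $p^e>1$, unramified outside $S$ and in particular above $\p$. Let $E'$ be the fixed field of the subgroup $C_1$ of order $p$. Let $\mathcal X$ be the Galois group of the maximal abelian extension of $E$ unramified outside $S$. There is a constant $c\in W$, independent of $S$, such that
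\[
\cL_{E,S}\equiv c\,\Ver(\cL_{E',S})\pmod{\Tr_C\,W\iw{\mathcal X}}.
\]
\end{prop}

\begin{proof}
We work over $W_e=W/p^e$ and mark objects attached to $E'$ with a prime. It suffices to compare modulo $p^e$ the integrals of a $C$-invariant, locally constant, $\Z$-valued function $f$ on $\mathcal X$.

Take $Q=\emptyset$ and $\mathcal V=1+\mathfrak m$ at $S$, where $\mathfrak m$ is a deep lattice that is free over the group ring of $C$. Then $\mathcal V$ is cohomologically trivial. By Hilbert's Theorem 90, the fixed set of $C_1$ on $\cT$ is $\cT'$. Each coset of $\mathcal V$ gives the Schwartz function of a single torsion point $x\ne0$ of some $\cA=\cA_{\mathfrak a}$. The total masses of the classes $\Eis(x)$ form a class $\alpha\in H_C^{d-1}(\cT,W_e)$ with
\[
c_E\,\cL_{E,S}(f)=\int_\cT f\alpha .
\]
Here $f$ is viewed as a function on the components of $\cT$. The coefficients are twisted by the orientation character, through which $C$ also acts on $\omega$.

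The group $C$ acts freely outside $\cT'$. The normal bundle of $\cT'$ comes from a fixed representation of $C$ on which $C$ acts freely outside $0$. Its Euler class is therefore invertible in Tate cohomology. By the localization theorem, $\int_\cT f\alpha$ is the quotient of $\int_{\cT'}f\alpha$ by this Euler class. So it is enough to prove that
\begin{equation}\label{eq:restr}
\alpha|_{\cT'}=\gamma\cup\varphi(\alpha')\quad\text{in }\widehat H_C^*(\cT',W_e)
\end{equation}
for a class $\gamma\in H^{d-d'}(C,W_e)$ that depends only on $E_\p/F_\p$.

Since $E/F$ is unramified above $\p$, we may use the same $x_0$ for $E$ and $E'$. Put $\fU_1=\fU'+p^2\fX$. Then $C_1$ acts freely on $(\fU\setminus\fU_1)\bmod p^2$. Over $\cT'$, the mass on $\fU\setminus\fU_1$ is thus a transfer from a finite cover on which $C$ acts freely, and it vanishes in Tate cohomology. We are left with the mass on $\fU_1$.

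Over $W_e$, the locally constant functions on $\fX$ act on $\Omega^d$ as invariant differential operators. They act on $H^*(\cA,\Omega^d)$ through evaluation at $0$. Inverting $\partial$ amounts to applying the idempotent $1_{\fU}$. The construction in (E2) works equally for every stable compact open subset of $\fX\setminus\{0\}$, compatibly with restriction.

Over $\cT'$ the point $x$ lies on the abelian subscheme $\cA'=\cA_{\mathfrak a\cap E'}$. The inclusion is dual to the trace $\fX\to\fX'$, which maps $\fU_1$ into $p\fU'$. The Gysin map for $\cA'\subset\cA$ preserves the class of $x$. It also commutes with translations by $\cA'$, and hence with the idempotent $1_{p\fU'}$. So the mass of $\Eis(x)$ on $\fU_1$ is the composite of the class for $(\cA',x,p\fU')$ with a local Gysin class in
\[
\Ext^{d-d'}_{W_e[\mathcal O_{E'_\p}^\times\rtimes C]}\big(1_{p\fU'}\Omega^{d'}(\widehat\cA'),W_e\big).
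\]
Here $\mathcal O_{E'_\p}^\times\simeq\mu\times\Z_p^{d'}$ is regarded as an abstract group. The first argument is free of rank one over its Iwasawa algebra. So its homology under $\mu\times\Z^{d'}$ is $W_e$, in degree $0$. The same holds for the whole group, because $\Z_p/\Z$ is uniquely $p$-divisible. The Gysin class is therefore the product of some $\gamma\in H^{d-d'}(C,W_e)$ with the invariant functional.

Let $\pi:\cA'\to\cA'^{\varphi}$ be the lift of Frobenius. It maps $x$ to $x^\varphi$, and it is the $p$-th power map on the formal tori. Its trace on $\Omega^{d'}$ restricts a measure to $p\fX'$ and then divides the variable by $p$. So the invariant functional is the trace of $\pi$ followed by the total mass on $\fU'$. The trace preserves cycle classes, and thus the value of the functional is $\varphi(\alpha')$. This proves \eqref{eq:restr}.
\end{proof}

\section{The cohomological term}\label{sec:coh}

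\subsection{Selmer complexes}\label{subsec:selmer}
Let $L/K$ be Galois with group $G$. Let $S$ contain the primes of $K$ above $\pb$ and the ramified primes that do not divide $\p$. For a Galois module $\mathbb T$ put
\[
D_S(\mathbb T)=\mathrm{Cone}\big(R\Gamma(G_{K,S\cup\p},\mathbb T(1))\to R\Gamma(K_\p,\mathbb T(1))\big)[-1].
\]
For finite $\mathbb T$ this complex is acyclic outside degrees $1$ and $2$, and its Euler characteristic is trivial. Hence $D_S(\Z_p[G]\iw\Gamma)$ is represented by a square matrix $\Theta$. We put
\[
\cC_S(\rho)=\det\rho(\Theta).
\]
This is a power series on $\Gamma$. It is compatible with induction, and it is well defined up to the determinant of a unit of $\Z_p[G]\iw\Gamma$. Adding a prime $v$ to $S$ multiplies it by $\det(1-\Fr_v)$, for a suitable choice of $\Theta$.

Put $Y=\Z_p[\Sigma_L]$, a free $\Z_p[G]$-module. Let $X_S$ be the group of divisors of degree zero on the primes of $L$ above $S$. Over $\C_p$, Kummer theory gives an exact sequence
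\begin{equation}\label{eq:coh}
0\to H^1(D_S)\to\mathcal O_{L,S}^\times\xrightarrow{\log_p}Y\to H^2(D_S)\to X_S\to0
\end{equation}
for $D_S=D_S(\Z_p[G])$. Dirichlet's regulator identifies the $S$-units with an extension of $Y$ by $X_S$. It thus trivializes the determinant of $D_S$. Let $\Reg(\rho)$ be the image of the basis given by $\Theta$.

Choose bases for $Y$ and for free representatives of $R\Gamma(L_\p,\Z_p(1))$, induced from the decomposition groups above $\p$. By Artin--Verdier duality, the dual of $R\Gamma_c(\mathcal O_{L,S\cup\p},\Z_p)$ is built from $D_S$, $R\Gamma(L_\p,\Z_p(1))$ and $Y$. So it acquires a basis. Let $\Reg_c(\rho)$ be the image of this basis under Dirichlet's regulator, and put
\[
a(\rho)=L^*_{S\cup\p}(\rho,0)/\Reg_c(\rho).
\]
By \cite{BF1,Bu}, the $p$-part of the ETNC is the assertion that $a\in\Det(\Z_p[G]^\times)$ for every isomorphism $\C\simeq\C_p$. By the class number formula, the values of $a$ on permutation characters lie in $\Z_p^\times$ and do not depend on the isomorphism.

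The numbers $\varrho_E$ are the values $\varrho(\ind_E1)$ of a homomorphism $\varrho$ on $R(G)$. It is the local constant of the induced representation of $G_{\Q_p}$, divided by its conductor and multiplied by the Euler polynomials $\det(1-\mathbf Nv^{-1}\Fr_v)$ for $v\mid\p$. We define the \emph{local term} $r$ by
\begin{equation}\label{eq:r}
a(\rho)\,r(\rho)=\varrho(\rho)\,L_S^*(\rho,0)/\Reg(\rho).
\end{equation}
It has the same ingredients as the invariant studied in \cite{Br,Ni}.

\begin{lemma}\label{lem:local}
The homomorphism $r$ depends only on the $G$-algebra $L_\p$ and the local bases. Its values on permutation characters are units. If $L/K$ is unramified above $\p$, then $r$ agrees on permutation characters with an element of $\Det(W[G]^\times)$.
\end{lemma}

\begin{proof}
By additivity, $r/\varrho$ is the product of two local factors. One is the leading term of the Euler factors above $\p$, with the logarithms $\log\mathbf Nv$ removed. The other is the image of the local basis under the valuations and $\log_p$.

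At $\ind_E1$ the first factor is $1$. The second is $\delta_E^{-1}\prod_{v\mid\p}\mathbf Nv$ up to a unit, because $\log_p$ preserves volumes locally. So $r(\ind_E1)$ is a unit.

The last assertion is the simplest case of \cite[Theorem 3.6]{Br}, and we recall the computation. If $L_w/K_v$ is unramified, then $R\Gamma(L_w,\Z_p(1))$ is an extension of the complex $1-\Fr_v$ on $\Z_p[G_v]$ by the principal units. The former cancels the Euler factor, as in the proof that the ETNC is independent of $S$. The filtration by higher unit groups lets us replace the principal units by $\mathcal O_{L_w}$, at the cost of a factor $\mathbf Nv^{\rho(1)}$. With the Euler polynomial in $\varrho$, this factor gives the unit $\mathbf Nv-\Fr_v$. The extension $\mathcal O_{L_w}/\mathcal O_{K_v}$ splits over $W$. The local constant is $\tau_K^{\rho(1)}$ times the determinant of a group element. What remains is the $\rho(1)$-th power of $\tau_K/\delta_K\mathfrak f_K\in W^\times$.
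\end{proof}

\subsection{Auxiliary primes}
Fix a non-principal ultrafilter on the natural numbers. The words ``almost all'' and ``limit'' refer to it. Let $\mathbb W$ be the inverse limit over $m$ of the ultrapowers of $W/p^m$. This is a complete discrete valuation ring, unramified over $W$.

Let $M/F$ be a finite Galois extension and put $M_\infty=Mk_\infty(\mu_{p^\infty})$. An \emph{auxiliary prime} is a sequence $q=(q_n)$ of primes of $F$ such that, for each finite subextension of $M_\infty/F$, almost all $q_n$ split completely in it. Choose uniformizers and generators of the residue fields. Then the valuation $\ord_q$ and the discrete logarithm $\log_q$ are defined modulo each $p^m$ for almost all $n$. We write
\[
\lambda_q=x_q\ord_q+y_q\log_q .
\]

For a finite set $Q$ of auxiliary primes, form the ultraproducts of the groups $\mathcal O_{M,Q_n}^\times/p^m$. Let $U_Q$ be their inverse limit, tensored with $\overline\Q_p$. The valuations make $U_Q$ an extension of $\overline\Q_p[Q_M]$ by $U_\emptyset$. Reciprocity for $\ell$ gives $\sum_\sigma\log_p\sigma(u)=0$ on $U_Q$. We therefore have a map
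\begin{equation}\label{eq:reg}
(\log_p,\lambda):U_Q\longrightarrow\overline\Q_p[\Sigma_M]^0\oplus\overline\Q_p[Q_M]
\end{equation}
between isomorphic representations of $\Gal(M/F)$. The superscript denotes elements of sum zero.

For a representation $\rho$, let $\Psi_\rho^Q$ be the determinant of \eqref{eq:reg} on $(\rho\otimes-)^{\Gal(M/F)}$. We normalize it by means of the valuations and of bases that are independent of $Q$. It is a polynomial in the $x_q$ and $y_q$, and setting $\lambda_q=\ord_q$ removes $q$. We write $\doteq$ for equality up to a non-zero constant independent of $Q$. Up to $\doteq$, the polynomial $\Psi_\rho$ is multiplicative and inductive in $\rho$.

Let $\fG$ be the group of sequences in $G_{M_\infty}$. By Kummer theory each $u\in U_Q$ defines a homomorphism $\fG\to\overline\Q_p$. It is non-zero if $u\ne0$, because the groups $H^1(M_\infty/M,\mu_{p^m})$ have bounded exponent. By Chebotarev's theorem, each $g\in\fG$ is the Frobenius of a new auxiliary prime, as far as finitely many given sequences of cocycles are concerned.

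\begin{lemma}\label{lem:global}
Let $Q$ be given, and let $g_0\in G_{F(\mu_{p^\infty})}$. There are an integer $c\geq 0$ and a finite set $T$ of sequences of primes, with Frobenius elements tending to $g_0$ in $\Gal(M_\infty/F)$, with the following property. For all $x_q,y_q\in\Z_p$, all $m$ and almost all $n$, there is a homomorphism $G_F\to\Z/p^m$ that is unramified outside $Q_n\cup T_n$ and restricts to $p^c\lambda_q$ at each $q\in Q$.
\end{lemma}

\begin{proof}
The Kummer cocycle of a non-zero limit of $Q$-units of $F$ is not constant on the coset $g_0\fG$. So finitely many elements of this coset separate such limits. Let $T$ realize them. Then $\sum\lambda_q$ is a $\Q_p$-linear combination of the $\log_t$, $t\in T$, on the $Q$-units. After clearing denominators, we obtain a character of a subgroup of the idele class group whose index divides the class number. A fixed multiple of it extends to the whole group.
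\end{proof}

\begin{lemma}\label{lem:irred}
Every $Q$ can be enlarged so that the following hold.
\begin{enumerate}
\item $\Psi_\rho^Q\neq0$ for all representations $\rho$ of $\Gal(M/F)$.
\item The $\Psi_\eta^Q$ for linear characters $\eta$ are irreducible and pairwise non-proportional.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a point $\lambda$ with all $\lambda_q\ne0$. Let $\mathcal K$ be the kernel of \eqref{eq:reg}, and let $\mathcal K'$ be the dual of its cokernel. An element of $\mathcal K'$ is a linear relation between the $\log_p\sigma$ and the $\lambda_w$, $w\in Q_M$, taken modulo the relation coming from $\ell$. By class field theory it defines a limit of characters of $G_M$ that are unramified above $\pb$. This limit is non-zero on $\fG$ unless it is a multiple of $\ell$.

So $\mathcal K$ and $\mathcal K'$ both embed into $\mathrm{Hom}(\fG,\overline\Q_p)$. Their sum is direct, since conjugation by $G_M$ acts through the cyclotomic character on the first and trivially on the second. Hence the image of $\fG$ is Zariski dense in the dual of $\mathcal K\oplus\mathcal K'$.

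Adjoin a prime $q$ with Frobenius $g\in\fG$, and take $\lambda_q=\ord_q+y\log_q$. At $y=0$ the kernel and cokernel are unchanged. By reciprocity, the derivative with respect to $y$ induces the pairing
\begin{equation}\label{eq:pair}
(u,\xi)\longmapsto\sum_{w\mid q}\log_w(u)\,\xi(\Fr_w)=\sum_{\tau\in\Gal(M/F)}(\tau u)(g)\,(\tau\xi)(g)
\end{equation}
on $\mathcal K\times\mathcal K'$. These two representations are dual to each other. So if $\mathcal K\ne0$, the pairing is non-zero for some $g$, and the corank drops for general $y$. Repeating this step proves (1). Property (1) persists when $Q$ grows.

Now assume (1) and $Q\ne\emptyset$. The polynomial $\Psi_\eta^Q$ is linear in each $\lambda_q$, hence square-free. On each component of its zero set choose a smooth point with all $\lambda_q\neq0$. There the $\eta$-parts of $\mathcal K$ and $\mathcal K'$ are lines, spanned by $u$ and $\xi$, say. Write
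\[
\Psi_\eta^{Q\cup\{q\}}=x_q\Psi_\eta^Q+y_qB_\eta .
\]
By \eqref{eq:pair}, the value of $B_\eta$ at the chosen point is a fixed non-zero multiple of $u(g)\xi(g)$. For general $g$ the polynomials $B_\eta$ and $\Psi_\eta^Q$ are therefore coprime, and $\Psi_\eta^{Q\cup\{q\}}$ is irreducible.

Suppose that $\Psi_\eta^Q$ and $\Psi_{\eta'}^Q$ are proportional and $\eta\ne\eta'$. Use the same point for both. The quadratic forms $u(g)\xi(g)$ and $u'(g)\xi'(g)$ are not proportional, so a general $g$ destroys the proportionality.
\end{proof}

\subsection{Algebraic derivatives}\label{subsec:algder}
Let $E/F$ be abelian with group $A$, and put $R=\Z_p[A]\iw\Gamma$. Let $S$ and $\Theta$ be as in \S\ref{subsec:selmer}, and let $\cC_S=\det\Theta\in R$. Let $Q$ be a set of auxiliary primes for $M=E$.

Over a finite quotient $\overline R$ of $R$, and for almost all $n$, replace the unramified local condition at each $q_n$ by $\tau_{\le1}R\Gamma(F_{q_n},\overline R(1))$. Through the valuations, the resulting complex is an extension of $\overline R^Q[-1]$ by $D_S$. So it is represented by a matrix $(\Theta,\mu)$. The discrete logarithms define a map from it to $\overline R^Q[-1]$, represented by a matrix $(\nu,\nu')$. Let $\overline R$ grow slowly with $n$ and take the limits of these matrices in the compact ring $R$. We put
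\[
\cC_S^Q=\det\begin{pmatrix}\Theta&\mu\\ y\nu&x+y\nu'\end{pmatrix},
\]
where $x$ and $y$ are the diagonal matrices with entries $x_q$ and $y_q$. Again, setting $\lambda_q=\ord_q$ removes $q$.

\begin{lemma}\label{lem:fitting}
\begin{enumerate}
\item Let $\eta$ be a character of finite order of $A\times\Gamma$ that is non-trivial on the decomposition group at each $v\in S$. Then $\eta(\cC_S^Q)\doteq\Psi_\eta^Q$.
\item Let $\chi$ be a continuous homomorphism from $R$ to the integers of a local field, of any characteristic. Suppose that $\chi$ is non-trivial at each $v\in S$ and that $\chi(1)$ is non-trivial at each $v\mid\p$. Then $\chi(\cC_S^Q)\ne0$ at $x=0$, $y=1$ for some $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As in \eqref{eq:coh}, Kummer theory identifies the $\eta$-part of the modified complex with the $\eta$-part of $\log_p:\mathcal O_{Q_n}^\times\to Y$, taken over the field cut out by $\eta$. The error is annihilated by an integer independent of $n$, and the identification respects $\ord_q$ and $\log_q$. So both polynomials are determinants of the same complex. The constant is independent of $Q$, because both are compatible with removing primes.

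(2) Work over the local field. By the hypothesis at $\p$, the kernel of $\chi(\Theta)$ embeds into $H^1(F,\chi(1))$. By Poitou--Tate duality and the hypothesis at $S$, the dual of its cokernel embeds into $H^1(F,\chi^{-1})$. Both characters are non-trivial on the abelian group $\Gal(E_\infty/F)$. So restriction to $E_\infty$ is injective on both spaces.

The two spaces have the same dimension, and a group is not the union of two proper subgroups. We can therefore choose successively $g_i\in G_{E_\infty}$ such that evaluation at the $g_i$ is an isomorphism on both. Let $Q$ consist of primes whose Frobenius elements tend to the $g_i$. Then $\nu$ restricts to this evaluation on the kernel, and by reciprocity $\mu$ is dual to it on the cokernel. So the matrix is invertible.
\end{proof}

\section{The main conjecture}\label{sec:mc}

\subsection{Comparison of derivatives}
If $Q$ is a set of auxiliary primes, the elements $\cL_S^{Q_n}$ have a limit $\cL_S^Q$. It is a polynomial in the $x_q$ and $y_q$ with coefficients in $\mathbb W[A]\iw\Gamma$.

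Let $\eta$ be a character of finite order of $G_F$. Divide $\cL_S^Q(\eta e^{t\ell})$ by the factors $1-(\eta e^{t\ell})(\Fr_v)$ for those $v\in S$ at which $\eta$ is unramified. By Lemma \ref{lem:formal}(1) the resulting Laurent series in $t$ is independent of $S$. Here $S$ need not contain the primes above $\pb$.

If $\eta\ne1$, the series has no pole, since we can choose $S$ so that none of these factors vanishes at $t=0$. We let $\Phi_\eta^Q$ be its constant term. If $\eta=1$, it has at most a simple pole, and we let $\Phi_1^Q$ be its residue. Let $h_F$ be the class number, and normalize $\Psi_1^Q$ by an oriented basis of the units. Proposition \ref{prop:cnf} and reciprocity for $\ell$ give
\begin{equation}\label{eq:trivial}
\Phi_1^Q=\pm\varrho_F\,\frac{h_F}{w_F}\,\Psi_1^Q .
\end{equation}

The identities of Proposition \ref{prop:interp} also hold for the $\Phi_{\eta_i}^Q$, if $M$ contains the fields of the $\eta_i$ and we use $\lambda_q$ at every prime above $q$. Indeed, apply Lemma \ref{lem:global} with $\ell(g_0)\neq0$, and let $\lambda$ be the resulting homomorphism. Apply the proposition to $\chi(1+\epsilon)^\lambda$, where $\chi$ is the tautological character of $\Gamma$. By Lemma \ref{lem:formal}(3), the lowest terms in $\epsilon$ give the desired identity multiplied by the Euler factors at $S\cup T$. In the limit these are non-zero series in $t$, and they can be cancelled.

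\begin{theorem}\label{thm:compare}
For every number field $F$ and every character $\eta$ of $G_F$ of finite order, we have $\Phi_\eta^Q\doteq\Psi_\eta^Q$.
\end{theorem}

\begin{proof}
\emph{Step 1.} Let $E/F$ be the cyclic extension cut out by $\eta$. By \eqref{eq:trivial} for $E$, the products of the $\Phi$ and of the $\Psi$ over all characters of $E/F$ agree up to a constant. The same holds for each subextension. For large $Q$ these products are non-zero. So the products over the faithful characters of $E/F$ agree as well.

Each factor is linear in every $\lambda_q$. By Lemma \ref{lem:irred} and unique factorization, there is a unique unit $j=j_F(\eta)$ modulo the order of $\eta$ such that
\[
\Phi_\eta^Q\doteq\Psi_{\eta^j}^Q .
\]
It is independent of $Q$ and $M$, since Lemma \ref{lem:irred} applies to arbitrarily large $Q$ and $M$. We must show that $j=1$.

\emph{Step 2.} Let $F'/F$ be abelian and put $\eta'=\eta|_{G_{F'}}$. By Artin formalism $\Phi_\eta$ divides $\Phi_{\eta'}$. The latter is proportional to the product of the $\Psi_\theta$ over the extensions $\theta$ of $\eta'^{\,j_{F'}(\eta')}$ to $G_F$. Hence
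\begin{equation}\label{eq:j}
j_F(\eta)\equiv j_{F'}(\eta')\quad\text{modulo the order of }\eta'.
\end{equation}

Let $\eta$ have order $m>1$, and let $M_0\supseteq E$ be Galois over $k$. Choose a character $\theta$ of $G_k$ of order $m$ that is unramified above $p$ and totally ramified at a prime that is unramified in $M_0$. Apply \eqref{eq:j} to $\eta$, $\theta$ and $\eta\theta$, with $F'$ cut out first by $\eta$ and then by $\theta$. This gives
\[
j_F(\eta)=j_F(\eta\theta)=j_F(\theta).
\]

By \eqref{eq:j} we have $j_{F_1}(\theta)=j_{M_0}(\theta)$ whenever $M_0/F_1$ is cyclic. By Artin's induction theorem, a multiple of the trivial character of $\Gal(M_0/F)$ is an integral combination of characters $\ind_{F_1}1$ for such $F_1$. Artin formalism and Lemma \ref{lem:irred} now give $j_F(\theta)=j_{M_0}(\theta)$. The same holds with $k$ in place of $F$. Thus $j_F(\eta)=j_k(\theta)$.

\emph{Step 3.} For $F=k$ we use two known results. Let $L/k$ be abelian and unramified outside $S$. Let $\varepsilon_L$ be the elliptic unit attached to $S$, smoothed at a fixed prime $\mathfrak c$. It is the Rubin--Stark element of rank one.

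First, by the interpolation formula in the proof of Proposition \ref{prop:interp}, $\cL_{k,S}$ is Katz's measure. His limit formula \cite[II.5.2]{dS} states that, up to a constant,
\[
(1-\mathbf N\mathfrak c\,\chi(\Fr_{\mathfrak c}))\,\cL_{k,S}(\chi)=\big(1-p^{-1}\chi(\Fr_\p)^{-1}\big)\sum_{\sigma\in\Gal(L/k)}\chi(\sigma)\log_p\sigma(\varepsilon_L).
\]

Second, the $p$-part of the ETNC holds for all abelian extensions of $k$, because $p$ splits \cite[Theorem B]{BH}. By \cite[Theorem 1.1]{BKS} it implies the $p$-part of the Mazur--Rubin--Sano conjecture. This says the following. Let $H\le\Gal(L/k)$, and suppose that the primes in $Q\subsetneq S$ split in $L^H$. Then $\sum_{h\in H}h(\varepsilon_L)\otimes h^{-1}$ vanishes to order $|Q|$. Its leading term is, up to sign, the contraction of the Rubin--Stark element of $L^H$ of rank $1+|Q|$ with the local reciprocity maps at $Q$.

Apply Lemma \ref{lem:global} with $\theta(g_0)\ne1$. Let $S$ consist of $Q_n$, $T_n$ and the primes ramified for $\theta$. Take $\chi=\theta(1+\epsilon)^\lambda$, and let $L^H$ be the field of $\theta$. Compare the coefficients of $\epsilon^{|Q|}$ in the limit formula and pass to the limit in $n$. By Lemma \ref{lem:formal}, the left-hand side gives a non-zero multiple of $\Phi_\theta^Q$. The right-hand side gives the determinant of $(\log_p,\lambda)$ on an element of the top exterior power of the $\theta$-part of $U_Q$, and this element is independent of $\lambda$. So $\Phi_\theta^Q$ is a multiple of $\Psi_\theta^Q$, and $j_k(\theta)=1$.
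\end{proof}

\subsection{The abelian main conjecture}

\begin{theorem}\label{thm:mc}
In the setting of \S\ref{subsec:algder} we have $\cL_S=u\,\cC_S$ with $u\in W[A]\iw\Gamma^\times$. If $A=1$, the value of $u$ at the trivial character is
\begin{equation}\label{eq:value}
u(1)=\mathrm{sg}(d_F,|S|)\,\varrho_F\,\zeta_{F,S}^*(0)/\Reg(1),
\end{equation}
where the sign $\mathrm{sg}(d,s)$ depends only on $d$ and $s$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:compare} and Lemma \ref{lem:fitting}(1), the identity $\cL_S^Q\,\cC_S=\cL_S\,\cC_S^Q$ holds at a Zariski dense set of characters. So it holds identically. The element $\cL_S$ is not a zero divisor by Proposition \ref{prop:interp}. On each component some $\cC_S^Q$ is non-zero. Hence $\cC_S$ is not a zero divisor either, and $u=\cL_S/\cC_S$ satisfies
\begin{equation}\label{eq:key}
u\,\cC_S^Q=\cL_S^Q\quad\text{for all }Q.
\end{equation}
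By faithful flatness, $u\,\cC_S^Q$ has coefficients in $W[A]\iw\Gamma$. So $u$ is integral at each prime that is contained in the kernel of a character as in Lemma \ref{lem:fitting}(2).

This applies to the minimal primes above $p$: twist the corresponding residual character of $A$ by the tautological character with values in $\mathbb F_p\iw{\Gamma'}$.

Next let $\eta$ be a character of $A$. Up to a unit, $\eta(u)$ does not change if we remove from $S$ the primes $v\nmid p$ at which $\eta$ is unramified. After this, the hypothesis of Lemma \ref{lem:fitting}(2) excludes only finitely many twists of $\eta$ in characteristic zero. So $\eta(u)$ has no pole along a prime of height one that does not divide $p$.

We conclude that $u\in W[A]\iw\Gamma$. Up to a unit, its norm to $W\iw\Gamma$ is the corresponding element for the field $E$. The right-hand side of \eqref{eq:value} is a unit by \eqref{eq:r} and Lemma \ref{lem:local}. So it only remains to prove \eqref{eq:value}.

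Let $A=1$ and $s=|S|$. Choose $Q$ and $\lambda$ with $\Psi=\Psi_1^Q(\lambda)\ne0$. We compare the coefficients of $t^{s-1}$ in \eqref{eq:key} at the character $e^{t\ell}$. Put $\Lambda=\prod_{v\in S}\ell(\Fr_v)\ne0$. By \eqref{eq:trivial} the coefficient on the right is
\[
\pm\varrho_F\,\frac{h_F}{w_F}\,\Lambda\Psi .
\]

Under \eqref{eq:coh}, the basis given by $\Theta$ is $\beta$ times the basis formed from the $S$-units and the standard bases of $Y$ and $X_S$, for some $\beta\in\C_p^\times$. The class number formula gives
\[
\zeta_{F,S}^*(0)/\Reg(1)=\pm h_S/(w_F\beta).
\]
At $t=0$, the matrix defining $\cC_S^Q$ has cokernel $X_S$. Its kernel consists of the limits of $(S\cup Q)$-units that are killed by $\log_p$ and $\lambda$. The derivative with respect to $t$ induces the cup product with $\ell$ between these spaces. Its component at $v\in S$ is $\pm\ell(\Fr_v)\ord_v$.

So the coefficient of $t^{s-1}$ in $\cC_S^Q$ is the determinant of $\log_p$, $\lambda$ and $s-1$ of these components, evaluated on the basis given by $\Theta$. The sum of the rows $\log_p\sigma$ is $-\sum_{v\in S}\ell(\Fr_v)\ord_v$. The valuations at $S$ have determinant $h_F/h_S$ on the $S$-units. The coefficient is therefore $\pm\beta\,(h_F/h_S)\,\Lambda\Psi$, and \eqref{eq:value} follows. The sign is independent of $|Q|$, since we may adjoin primes with $\lambda_q=\ord_q$.
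\end{proof}

\section{Equivariant Tamagawa numbers}\label{sec:etnc}

\subsection{Non-abelian congruences}
Fix $L/K$ and $\Theta$ as in \S\ref{subsec:selmer}. Units lift along surjections of group rings. So we may extend $\Theta$ to a system of choices along a cofinal tower of Galois extensions of $K$, compatible up to Euler factors. By Brauer induction and Proposition \ref{prop:interp}, the series $\cL_{F,S}(\eta)$ define a function $\cL_S(\rho)$ on $\Gamma$ for each $\rho\in R(G_K)$ and each large enough $S$. Let $u(\rho)$ be the value of $\cL_S(\rho)/\cC_S(\rho)$ at the trivial character of $\Gamma$. By Theorem \ref{thm:mc}, this is an integral homomorphism
\[
u:R(G_K)\longrightarrow\C_p^\times .
\]

\begin{prop}\label{prop:udet}
If $L/K$ is unramified above $\p$, or if $G$ has abelian Sylow $p$-subgroups, then the restriction of $u$ to $R(G)$ lies in $\Det(W[G]^\times)$.
\end{prop}

\begin{proof}
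We apply Proposition \ref{prop:reduction}, which settles the second case. In the first case, let $B\times P$ and $\chi$ be as in that proposition. Let $\cP$ be the group of Proposition \ref{prop:pgroup} for the field $L^{B\times P}$. Twist $u$, $\cL$ and $\cC$ by $\chi$ without changing the notation. This commutes with $\Ver$, since $\varphi\circ\chi=\chi^p$. We must verify \eqref{eq:T} for a cyclic layer $E/F$ of $\cP$, with group $C$ of order $p^e$.

Put $w=u_E-c\,\Ver(u_{E'})$, with $c$ as in Proposition \ref{prop:smith}. That proposition and Lemma \ref{lem:wall}, applied to $\Theta$, show that
\begin{equation}\label{eq:cancel}
w\,\cL_{E,S}\equiv0
\end{equation}
modulo traces, for every large $S$. Fix a finite $C$-stable quotient $A$ of the abelianized group of $E$. We show that $w$ vanishes in the local Artinian ring $\mathcal R=W[A]^C/\Tr_CW[A]$.

Apply Lemma \ref{lem:fitting}(2) over $F$ to the product of $\chi\bmod p$ and the tautological character of $\Gamma'$. Let $Q$ be the resulting set. Take $T$ and a global homomorphism $\lambda$ from Lemma \ref{lem:global}, with $g_0$ non-trivial in $\Gamma'$ and with $\lambda$ restricting to $p^{c_0}\log_q$ at $Q$. Then $\Gamma'$ and $\lambda$ are unramified above $\p$ and invariant under $C$. So we may map \eqref{eq:cancel} for $S\cup Q_n\cup T_n$ to $\mathcal R\iw{\Gamma'}[\epsilon]/\epsilon^m$ by means of $(1+\epsilon)^\lambda$. In the limit we get an equation
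\[
w_\infty\,\cL_\infty=0\quad\text{in }(\mathbb W\otimes_W\mathcal R)\iw{\Gamma'}\iw\epsilon .
\]

Modulo the maximal ideal of $\mathcal R$, the series $\cL_\infty$ is the $p^e$-th power of the corresponding series for $F$, by Proposition \ref{prop:interp}. Apply Lemma \ref{lem:formal}(3) to the latter with $b=\epsilon^{p^{c_0}}$. One of its coefficients is $\pm\cL_S^Q$ times the Euler factors at $T$. This is non-zero modulo $p$ by \eqref{eq:key} and the choice of $Q$ and $g_0$. So $\cL_\infty$ is not a zero divisor, and $w_\infty=0$. The constant term of $w_\infty$ is $w$.

It remains to see that $c\equiv1\bmod p^e$. Taking $A=1$ gives
\[
u_E(1)\equiv c\,\varphi(u_{E'}(1))\pmod{p^e}.
\]
Lemma \ref{lem:wall}, applied to the image of $u_F$ in $W[C]^\times$, gives the same congruence with $1$ in place of $c$.
\end{proof}

\subsection{The sign}
By \eqref{eq:r} and \eqref{eq:value}, for each intermediate field $E$ of $L/K$ we have
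\begin{equation}\label{eq:uar}
u(\ind_E1)=\mathrm{sg}(d_E,|S_E|)\,a(\ind_E1)\,r(\ind_E1).
\end{equation}
The sign is independent of $k$ and $p$, so it can be determined from known cases.

\begin{lemma}\label{lem:sign}
There is $\beta\in\{\pm1\}$ such that $\mathrm{sg}(d,s)=\beta^d$.
\end{lemma}

\begin{proof}
Adjoin a prime $v$ to $S$ in \eqref{eq:value}. This leaves $u$ unchanged. It multiplies the right-hand side by the ratio of $\log\mathbf Nv$ to the regulator of the local complex of rank one at $v$, which is a universal sign. Hence $\mathrm{sg}(d,s)=f(d)\,\alpha\beta^d\gamma^s$ with signs $\alpha,\beta,\gamma$, where we may normalize $f(1)=f(2)=1$. By \eqref{eq:uar}, the map $\ind_E1\mapsto f(d_E)$ respects all relations between permutation characters.

Let $l$ be a prime. The standard relation in the dihedral group of order $2l$, which is the four-group if $l=2$, gives $f(2ld)=f(2d)$. So $f=1$ on even integers. For odd $l$, let $V$ be a faithful irreducible $\mathbb F_2[C_l]$-module. In $V\rtimes C_l$ we have
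\[
\ind_{C_l}1=1+\sum_\eta(\ind_{\ker\eta}1-\ind_V1),
\]
where $\eta$ runs over the orbits of non-trivial characters of $V$. Their number is odd, so $f(ld)=f(d)$. These solvable groups occur over every number field, and thus $f=1$.

Now take $p=2$ and $K=k=\Q(\sqrt{-7})$. Let $L=k(\sqrt x,\sqrt y)$, where $x$ and $y$ are distinct odd prime elements that are squares at $\p$, and $y$ is a square modulo $x$. At $\pb$, let them either both be squares or lie in the classes of $-1$ and $5$. In both cases $x$ is a square modulo $y$ by Hilbert reciprocity. So the number of primes with full decomposition group is $0$ in the first case and $1$ in the second. It has the same parity as $|S_L|$.

Here $u$, $a$ and $r$ all come from units of $W[G]$, by Theorem \ref{thm:mc}, \cite[Theorem B]{BH} and Lemma \ref{lem:local}. So the sign in \eqref{eq:uar} comes from a unit of finite order, which is $\pm g$ for some $g\in G$. Its value on the regular character is $1$. Hence $\alpha\gamma^{|S_L|}=1$ in both cases, and $\alpha=\gamma=1$.
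\end{proof}

\subsection{Consequences}
We first state the result for an arbitrary finite group.

\begin{theorem}\label{thm:general}
Let $L/K$ be a Galois extension with group $G$ such that $K\supseteq k$ and $L/K$ is unramified above $\p$. Then the homomorphism $a$ agrees on all permutation characters with the determinant of a unit of $W[G]$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:sign} the sign in \eqref{eq:uar} is a power of $\Det(-1)$. Now apply Proposition \ref{prop:udet} and Lemma \ref{lem:local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $G$ is of permutation type, $a$ takes values in $\Z_p^\times$ and is independent of the isomorphism $\C\simeq\C_p$. By the remark after Proposition \ref{prop:reduction}, it suffices to show that $a\in\Det(W[G]^\times)$. In case (1) this is Theorem \ref{thm:general}.

In case (2), use weak approximation on the coefficients of polynomials to choose a $G$-extension $L_1/K$ that splits completely above $\pb$ and satisfies $L_{1,\p}\simeq L_\p$ as $G$-algebras. Case (1), with the roles of $\p$ and $\pb$ exchanged, gives the $p$-part of the ETNC for $L_1/K$. So \eqref{eq:uar} and Proposition \ref{prop:udet} show that the local term of $L_1/K$ at $\p$ lies in $\Det(W[G]^\times)$. By Lemma \ref{lem:local} this is also the local term of $L/K$. A second application of \eqref{eq:uar} and Proposition \ref{prop:udet} completes the proof.
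\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:one} and \ref{cor:two}]
If $p\nmid|G|$, then $\Z_p[G]$ is a maximal order, and the $p$-part holds because $a$ takes values in $\Z_p^\times$. The primes dividing $|G|$ are covered by case (1) of Theorem \ref{thm:main} for the first corollary and by case (2) for the second. The remaining assertions follow from the ETNC by \cite{Bu} and \cite{BKS}.
\end{proof}

\end{document}
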